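\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fD}{\mathfrak D}
\newcommand{\obQ}{\overline{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\sw}{sw}

\newtheorem{pr}{Proposition}[section]
\newtheorem{thm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[pr]{Example}
\newtheorem{question}[pr]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Higher circular units in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer, for every prime $\ell\geq 19$, Ihara's question on the size of the group of higher circular $\ell$-units contained in $\bQ(\mu_{\ell^\infty})$: its elements are the $\ell$-power roots of classical circular units. In the cyclotomic tower over an arbitrary number field, the higher circular units have finite rank modulo the classical ones.
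\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be an odd prime. The numbers $1-\zeta$ with $1\neq\zeta\in\mu_{\ell^m}$ generate the group $C_m$ of circular $\ell$-units. Its index in the group of all $\ell$-units of $\bQ(\mu_{\ell^m})$ is the class number $h_m^+$ of the maximal real subfield, by a theorem going back to Kummer \cite[Theorem 8.2, Corollary 4.13]{washington}. Put $C=\bigcup_m C_m$.

Anderson and Ihara discovered a non-abelian enlargement of $C$. A finite subset of $\bP^1(\obQ)$ is called {\it elementary} if it can be reached from $\{0,1,\infty\}$ by repeating two operations. One replaces $S$ by $S^{1/\ell}=\{z\mid z^\ell\in S\}$, and the other applies a M\"obius transformation taking three points of $S$ to $0,1,\infty$. The group $E\subset\obQ^\times$ of {\it higher circular $\ell$-units} is generated by the sets $S\setminus\{0,\infty\}$ for all elementary $S$. It contains $C$, and it contains all $\ell$-th roots of each of its elements.

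\begin{thm}[Anderson--Ihara \cite{anderson-ihara}]\label{ai theorem}
The elements of $E$ are $\ell$-units. The field $\Omega=\bQ(E)$ is the fixed field of the kernel of the outer action of $G_\bQ$ on the pro-$\ell$ fundamental group of $\bP^1_{\obQ}\setminus\{0,1,\infty\}$. It is a pro-$\ell$ extension of $\bQ(\mu_{\ell^\infty})$ unramified outside $\ell$.
\end{thm}

Ihara ends his ICM address \cite[\S 6.5]{ihara} with two problems: whether $\Omega$ is the maximal extension with these two properties, and how large the groups $E$ and $E\cap\bQ(\mu_{\ell^\infty})$ are. The first has a positive answer for odd regular primes by the work of Sharifi \cite{sharifi} and Brown \cite{brown}; see \cite{rasmussen-tamagawa} and \cite{ishii} for related results. This paper is about the second. Our main result says that products of nested radicals contribute nothing to the cyclotomic field beyond the elements that are visibly there. Fix an embedding $\obQ\subset\obQ_\ell$.

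\begin{thm}\label{main theorem}
Let $\ell\geq 19$. If $x\in E$ lies in $\bQ(\mu_{\ell^\infty})$, or more generally in the maximal abelian extension $\bQ_\ell^{\ab}$ of $\bQ_\ell$, then $x^{\ell^k}\in C$ for some $k\geq 0$.
\end{thm}

\begin{cor}\label{class number formula}
For $\ell\geq 19$ and $m\geq 1$, the index of $E\cap\bQ(\mu_{\ell^m})$ in the group of $\ell$-units of $\bQ(\mu_{\ell^m})$ is the prime-to-$\ell$ part of $h_m^+$.
\end{cor}

For instance, $h_1^+$ is even for $\ell=163$, so some units of $\bQ(\mu_{163})$ are not higher circular. No regularity or Vandiver hypothesis is imposed on $\ell$. Over an arbitrary base field, Theorem \ref{main theorem} remains true up to a bounded error:

\begin{thm}\label{tower theorem}
Let $\ell\geq 19$. For every number field $K$ the group $(E\cap K(\mu_{\ell^\infty}))/C$ has finite rank.
\end{thm}

Thus $E\cap K(\mu_{\ell^m})$ has rank $\frac12(\ell-1)\ell^{m-1}+O(1)$ as $m\to\infty$, with a main term that does not depend on $K$. The primes $\ell\leq 17$ are not covered by our arguments, see Subsection \ref{small primes}.

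Let $\Lambda$ be the set of cross-ratios of quadruples of distinct points of elementary sets; it generates $E$. The next two examples show the mechanism behind the theorems and the way in which it can fail.

\begin{example}\label{norm example}
Let $M=\bQ(\mu_{\ell^\infty})$ and $\lambda\in\Lambda$. One more root extraction produces the unit $1-\lambda^{1/\ell}$. If $\lambda$ is not an $\ell$-th power in $M(\lambda)$, the norm of this unit to $M(\lambda)$ is the simpler unit $1-\lambda$. If this happens at every stage, we can follow the norms all the way down to $C$. If instead $\lambda^{1/\ell}$ already lies in $M(\lambda)$, we get no information about the norm of $1-\lambda^{1/\ell}$ to $M$.
\end{example}

\begin{example}\label{accident example}
Such accidents do occur. The cross-ratio of $u,u^{-1},1,\infty$ equals $-u$, so a quotient of two differences can collapse to a root of unity, which is an $\ell$-th power in $M$. For $\ell=2$, the points $\pm\sqrt2,\pm1$ lie in an elementary set, and their cross-ratio $(3-2\sqrt2)^2$ is a square in the field that it generates.
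\end{example}

Most of the paper is devoted to ruling out all accidents other than roots of unity. The statement is local.

\begin{pr}[Proposition \ref{kummer main}]\label{kummer intro}
Let $\ell\geq19$ and let $K$ be a finite extension of $\bQ_\ell$. Apart from roots of unity, only finitely many $\lambda\in\Lambda$ are $\ell$-th powers in $K(\mu_{\ell^\infty},\lambda)$. If $K/\bQ_\ell$ is unramified, there are none.
\end{pr}

To prove this we follow the differential $\dlog\lambda$ through the tower of radicals that produces $\lambda$, and show that its order stays close to the different. The cross-ratio of four new points has a differential that is a sum of up to four terms, and the difficulty is that they may cancel. A cancellation, however, would take place at all Galois conjugates at once. We show in Section \ref{cancellation section} that this limits its depth, even after subtracting the differential of a root of unity, unless the cross-ratio is a ratio of two of the points or is close to the collapse of Example \ref{accident example}. In these two cases we pass to the previous field of the tower.

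The use of differentials to measure ramification goes back to Fontaine \cite{fontaine}, and their relation to conductors of characters was developed by Kato \cite{kato}. We only need elementary forms of these ideas, recalled in Section \ref{differentials section}. One step of Section \ref{cancellation section} is an instance of the rectification principle of additive combinatorics, cf. \cite{bilu-lev-ruzsa}.

\medskip
{\bf Notation.} From now on $\ell\geq19$, except in Subsection \ref{small primes}. The valuation $v$ on $\obQ_\ell$ satisfies $v(\ell)=1$, and
\[
\eta=\frac1{\ell-1},\qquad \eps=2\eta^2,\qquad\text{so that}\qquad 18\eta\leq1,\quad 9\eps\leq\eta,\quad \ell\eps=2\eta+\eps .
\]
We will use freely that $v(\zeta-1)\leq\eta$ for a root of unity $\zeta\neq1$, that $v(x^\ell-1)=1+v(x-1)$ if $v(x-1)>\eta$, and that $x$ is an $\ell$-th power in $\bQ_\ell(x)$ if $v(x-1)>\ell\eta=1+\eta$.

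Put $W=\pm\mu_{\ell^\infty}\subset C$. By Theorem \ref{ai theorem}, this is the group of all roots of unity in $\Omega$. For a field $F$ write $F_\infty=F(\mu_{\ell^\infty})$. If $F\supset\mu_\ell$ is finite over $\bQ_\ell$, Kummer theory gives
\begin{equation}\label{cyclotomic kummer}
F^\times\cap F_\infty^{\times\ell}=(W\cap F)\cdot F^{\times\ell}.
\end{equation}
For $R\subset\bP^1$ write $R^\times=R\setminus\{0,\infty\}$. Cross-ratios are normalized by
\[
[a,b;p,q]=\frac{(a-p)(b-q)}{(a-q)(b-p)}=[p,q;a,b],\qquad [a,b;0,\infty]=a/b .
\]

\section{Elementary sets}

Let $\Lambda_n\subset\Lambda$ be the set of cross-ratios of the elementary sets reached with at most $n$ root extractions. It is stable under $\lambda\mapsto1-\lambda$, and $\Lambda_0=\emptyset$. We first check that points of an elementary set are never very close $\ell$-adically.

\begin{lm}\label{distances}
Every $\lambda\in\Lambda$ satisfies $|v(\lambda)|\leq2\eta+\eps$. If $S$ is elementary and $z\neq z'$ are points of $(S^{1/\ell})^\times$, then $|v(z/z')|\leq\eps$ and $v(z/z'-1)\leq\eta$.
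\end{lm}

\begin{proof}
Suppose that the first assertion holds for the cross-ratios of $S$. If $(z/z')^\ell=1$, the second assertion is clear. Otherwise $(z/z')^\ell$ and $1-(z/z')^\ell$ are cross-ratios of $S$, and it follows from $2\eta+\eps=\ell\eps<\ell\eta$.

Consequently $v(z-z')-\min(v(z),v(z'))\in[0,\eta]$. For four points of $S^{1/\ell}$, the number $v([a,b;p,q])$ therefore differs by at most $2\eta$ from the signed length of the intersection of two intervals, with endpoints $v(a),v(b)$ and $v(p),v(q)$. Here $v(0)=+\infty$ and $v(\infty)=-\infty$. This length is at most $\eps$, so the first assertion holds for $S^{1/\ell}$, and we conclude by induction.
\end{proof}

To control the field containing a cross-ratio, we keep only the points involved in its construction. A {\it chain} of length $n\geq1$ is a sequence of finite sets $X_0=\{1\},R_1,X_1,\dots,R_n,X_n$ such that, for $1\leq j\leq n$,
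\begin{enumerate}[(i)]
\item $R_j\subset\bP^1(\obQ)$ has at least four points, and $\{z^\ell\mid z\in R_j^\times\}=X_{j-1}$;
\item $1\in X_j\subset\obQ^\times$, and a chosen M\"obius transformation maps $R_j$ onto $X_j\cup\{0,\infty\}$.
\end{enumerate}
If $p,q\in R_j$ are the points sent to $0,\infty$, then the ratios of distinct elements of $X_j$ are the numbers $[a,b;p,q]$ with $a,b\in R_j\setminus\{p,q\}$ distinct. There are finitely many chains of each length.

\begin{lm}\label{chains}
In every chain, $X_j\cup\{0,\infty\}$ is contained in an elementary set reached with $j$ root extractions. Conversely, for every $\lambda\in\Lambda_n$ there is a chain of length $m\leq n$ with $X_m=\{1,\lambda\}$.
\end{lm}

\begin{proof}
The first claim is immediate by induction. For the second, let $S$ be reached with $n$ extractions and let $R\subset S$ have at least four points. We show that $R$ is projectively equivalent to the set $R_m$ of a chain of length $m\leq n$; the last M\"obius transformation can then be chosen at will.

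We may assume that $S=S_1^{1/\ell}$, with $S_1$ reached with $n-1$ extractions. Choose $z_0\in R^\times$ and put $X=\{(z/z_0)^\ell\mid z\in R^\times\}$. If $X=\{1\}$, take $R_1=z_0^{-1}R$. Otherwise $X\cup\{0,\infty\}$ has at least four points and is projectively equivalent to a subset of $S_1$. By induction $X$ is the last term of a chain of length at most $n-1$, to which we append $z_0^{-1}R$.
\end{proof}

\section{Logarithmic differentials}\label{differentials section}

Let $F$ be a finite extension of $\bQ_\ell$ with uniformizer $\pi_F$ and absolute different $\fD_F$, and put
\[
d(F)=v(\fD_F)+v(\pi_F).
\]
We have $d(\bQ_\ell)=1$, and $d(F')\geq d(F)$ for a finite extension $F'/F$, with equality if it is tamely ramified \cite[Chapter III]{serre}.

The module of logarithmic differentials is the quotient of $\Omega^1_{\cO_F/\bZ_\ell}\oplus(\cO_F\otimes F^\times)$ by the relations $dx=x\dlog x$ for non-zero $x\in\cO_F$, where $\dlog x=1\otimes x$. Equivalently, it is obtained from $\Omega^1_{\cO_F/\bZ_\ell}=(\cO_F/\fD_F)\,d\pi_F$ by adjoining $\dlog\pi_F$ subject to $\pi_F\dlog\pi_F=d\pi_F$. It is therefore generated by $\dlog\pi_F$, with annihilator $\pi_F\fD_F$. For $x\in F^\times$ write
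\[
\dlog x=\partial_Fx\cdot\dlog\pi_F,\qquad \delta(x)=\max\bigl(0,\,d(F)-v(\partial_Fx)\bigr).
\]
The element $\partial_Fx\in\cO_F$ is well defined, and is additive in $x$, modulo elements of valuation at least $d(F)$. In particular,
\begin{equation}\label{power criterion}
\delta(xy^{\pm1})\leq\max(\delta(x),\delta(y)),\qquad \delta(x)\leq d(F)-1\ \text{ for }x\in F^{\times\ell}.
\end{equation}

\begin{lm}\label{chain rule}
If $\mu_\ell\subset F\subset F'$, then $v(\partial_{F'}\pi_F)=d(F')-d(F)$. Hence $\delta(x)$ does not depend on the field $F\supset\bQ_\ell(\mu_\ell,x)$ used to compute it.
\end{lm}

\begin{proof}
Write $d\pi_F=c\,d\pi_{F'}$. The quotient of $\Omega^1_{\cO_{F'}/\bZ_\ell}$ by this element is $\Omega^1_{\cO_{F'}/\cO_F}\simeq\cO_{F'}/\fD_{F'/F}$. Since $F/\bQ_\ell$ is ramified, $v(\fD_{F'/F})<v(\fD_{F'})$, so $v(c)=v(\fD_{F'/F})$. Now use the congruence $\pi_F\,\partial_{F'}\pi_F\equiv c\,\pi_{F'}$ modulo $\pi_{F'}\fD_{F'}$.
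\end{proof}

We always compute $\delta$ in a field containing $\mu_\ell$. The useful feature of the next bound is that it does not depend on the number of radicals.

\begin{lm}\label{different bound}
Let $\mu_\ell\subset F$, let $X\subset F^\times$ be finite and non-empty, and put $\delta=\max_{x\in X}\delta(x)$. Then $F'=F(X^{1/\ell})$ satisfies
\[
d(F')\leq\max(\delta+1,d(F))+\eta .
\]
\end{lm}

\begin{proof}
For a character $\chi$ of $\Gal(F'/F)$ with conductor $\mathfrak f$, put $\sw(\chi)=v(\mathfrak f)-v(\pi_F)$ if $\chi$ is ramified, and $\sw(\chi)=0$ otherwise. The conductor-discriminant formula \cite[Chapter VI]{serre} says that $d(F')-d(F)$ is the average of the numbers $\sw(\chi)$.

A ramified $\chi$ is the Kummer character of some $x$ in the group generated by $X$. We use Hecke's computation of its conductor, see \cite[Theorem 10.2.9]{cohen}. After multiplication by an $\ell$-th power, $x$ becomes an element $x'$ of one of two kinds:
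\begin{itemize}
\item $v(x')/v(\pi_F)$ is prime to $\ell$, and then $\sw(\chi)=\ell\eta$;
\item $x'=1+y$, where $0<v(y)<\ell\eta$ and $v(y)/v(\pi_F)$ is prime to $\ell$, and then $\sw(\chi)=\ell\eta-v(y)$.
\end{itemize}
In both cases $\partial_Fx'$ is represented by an element of valuation $\ell\eta-\sw(\chi)$. On the other hand, $\partial_Fx'\equiv\partial_Fx$ modulo $\ell$, and $v(\partial_Fx)\geq d(F)-\delta$. Therefore $\sw(\chi)\leq1+\eta-\min(1,d(F)-\delta)$. This bound also holds for unramified $\chi$, and averaging proves the lemma.
\end{proof}

\section{Cancellation in a cross-ratio}\label{cancellation section}

Let $F\supset\mu_\ell$ be finite over $\bQ_\ell$, and let $R\subset\bP^1(\obQ_\ell)$ be a finite set with $z^\ell\in F$ for all $z\in R^\times$. Put $F'=F(R^\times)$. Suppose that we are given elements $w_z\in\cO_F$ for $z\in R^\times$. The {\it weight} of a monomial $\prod z^{n_z}$ is the image of $\sum n_zw_z$ in the residue field of $F$. We assume:
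\begin{enumerate}
\item[(H1)] every monomial whose value lies in $F$ has weight zero;
\item[(H2)] $|v(z/z')|\leq\eps$ and $v(z/z'\pm1)\leq\eta$ for all $z\neq z'$ in $R^\times$.
\end{enumerate}

Let $Q=(a,b,p,q)$ be a quadruple of distinct points of $R$. An {\it edge} is a pair $e=(x,y)\in\{a,b\}\times\{p,q\}$ of points of $R^\times$. Put $u_e=x/y$ and $\omega_e=w_x-w_y$. Let $s_e=1$ for $e=(a,p),(b,q)$, and $s_e=-1$ for the other two pairs. Differentiating the cross-ratio as a rational function of its arguments, we define
\begin{equation}\label{f definition}
f_Q=\sum_{x\in Q\cap R^\times}w_x\,x\frac{\partial}{\partial x}\log[a,b;p,q]=\kappa_0+\sum_e\frac{s_e\omega_e}{u_e-1},\qquad\text{where }\kappa_0\in\cO_F .
\end{equation}

Call $Q$ {\it mixed} if it contains two points of $R^\times$ of different weights. Call it {\it exceptional} in the following two cases.
\begin{enumerate}
\item[(A)] One of the pairs $\{a,b\}$, $\{p,q\}$ is $\{0,\infty\}$.
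\item[(B)] One of the two pairs is $\{y,0\}$ or $\{y,\infty\}$ and the other is $\{y',y''\}$, where $y,y',y''\in R^\times$ and $\xi=y'y''/y^2$ satisfies $v(\xi-1)>4\eta$.
\end{enumerate}
In case (B) we have $\xi\in F$, because a different conjugate $\zeta\xi$ would have $v(\zeta\xi-1)=\eta$. If $Q$ is also mixed, $y'/y$ must therefore have non-zero weight.

\begin{pr}\label{cancellation}
If $Q$ is mixed, then $v(f_Q)<15\eta$. If $Q$ is mixed and not exceptional, then $v(f_Q-\kappa)<15\eta$ for every $\kappa\in F$.
\end{pr}

The Galois action enters through the following lemma. Let $\Gamma\subset\Gal(F'/F)$ be the subgroup fixing all monomials of weight zero. By (H1) and Kummer theory, $\Gamma$ acts on two monomials by the same character if and only if they have the same weight. For $P\in F'$, let $\nu(P)$ be the least valuation of its $\Gamma$-eigencomponents.

\begin{lm}\label{vandermonde}
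If $P$ has at most $m$ non-zero eigencomponents, then $v(P)\leq\nu(P)+(m-1)\eta$.
\end{lm}

\begin{proof}
Let $P_\chi$ be a component of least valuation. For every other character $\psi$ occurring in $P$, choose $\sigma_\psi\in\Gamma$ with $\psi(\sigma_\psi)\neq\chi(\sigma_\psi)$. The operator $\prod_\psi(\sigma_\psi-\psi(\sigma_\psi))$ does not decrease valuations. It sends $P$ to $P_\chi\prod_\psi(\chi(\sigma_\psi)-\psi(\sigma_\psi))$, and each factor of the last product has valuation $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cancellation}]
We first treat exceptional quadruples. In case (A), $f_Q$ is a unit. In case (B), the substitution $z\mapsto1/z$, $w_z\mapsto-w_z$ lets us assume that the fourth point is $\infty$. Put $u=y'/y$, $u'=y''/y$, $\omega=w_{y'}-w_y$ and $\omega'=w_{y''}-w_y$. Then
\[
\pm f_Q\,(u-1)(u'-1)=(\omega-\omega')\xi-\omega u+\omega'u' .
\]
The three terms have distinct weights and $\omega$ is a unit, so Lemma \ref{vandermonde} gives $v(f_Q)\leq2\eta+3\eps$.

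Now let $Q$ be mixed and not exceptional. Call an edge {\it moving} if $\omega_e$ is a unit, and let $k$ be the number of moving edges. The edges connect all points of $Q\cap R^\times$, so $k\geq1$. The terms of (\ref{f definition}) coming from the other edges are $\Gamma$-invariant. It thus suffices to prove $v(h)<15\eta$ for
\[
h=\kappa+\sum_{e\text{ moving}}\frac{s_e\omega_e}{u_e-1},\qquad\kappa\in(F')^\Gamma\text{ arbitrary}.
\]
Reversing an edge, that is, replacing $(u_e,\omega_e)$ by $(u_e^{-1},-\omega_e)$, only changes $\kappa$. So the assertion is invariant under exchanging $a$ with $b$, $p$ with $q$, or one pair with the other. Clearing denominators gives
\[
P=h\prod_{e\text{ moving}}(u_e-1)=\sum_I(-1)^{k-|I|}c_Iu_I,\qquad u_I=\prod_{e\in I}u_e,\quad c_I=\kappa-\sum_{e\notin I}s_e\omega_e,
\]
where $I$ runs over the subsets of the set of moving edges, and complements are taken in that set. Put $\nu=\nu(P)$, and let $m$ be the number of distinct weights of the $u_I$. By Lemma \ref{vandermonde} and (H2),
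\begin{equation}\label{basic estimate}
v(h)\leq\nu+(m-1)\eta+k\eps .
\end{equation}

Say that $I$ is {\it isolated} if no $u_J$ with $J\neq I$ has the weight of $u_I$. Then the complement of $I$ is isolated too, and $v(c_I)\geq\nu-|I|\eps$. Hence
\begin{equation}\label{two isolated}
\nu\leq\max(|I|,|J|)\,\eps\quad\text{if $I$ and $J$ are isolated and $c_I-c_J$ is a unit.}
\end{equation}
For $k\leq3$ we have $m\leq8$, so it is enough to show that $\nu\leq5\eta$.

\smallskip
{\it One moving edge.} Both subsets are isolated, and (\ref{two isolated}) applies.

\smallskip
{\it Two moving edges.} Number them $1,2$, and let $\theta_i$ be the weight of $u_i$. If $\theta_2=-\theta_1$, reverse the second edge. Now $\emptyset$ and $\{1,2\}$ are isolated. If $\theta_1\neq\theta_2$, apply (\ref{two isolated}) to $\emptyset$ and $\{1\}$. If $\theta_1=\theta_2$ and $s_1=s_2$, apply it to $\emptyset$ and $\{1,2\}$. In the remaining case, the component of $P$ of weight $\theta_1$ is
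\[
s_1\omega_1(u_2-u_1)-c_\emptyset u_1-c_{\{1,2\}}u_2,
\]
which gives $\nu\leq v(u_2/u_1-1)+4\eps$.

The two edges have opposite signs, so they share a vertex $y$. Let $y',y''$ be their other endpoints. If no edge was reversed, then $u_2/u_1=(y'/y'')^{\pm1}$ and (H2) applies. If an edge was reversed, then $u_2/u_1=(y'y''/y^2)^{\pm1}$, and $y',y''$ have different weights. The fourth point is then $0$ or $\infty$, since otherwise there would be a third moving edge. As $Q$ is not exceptional, $v(u_2/u_1-1)\leq4\eta$. In all cases $\nu\leq4\eta+4\eps$.

\smallskip
{\it Three moving edges.} We may take them to be $(a,q),(b,p),(b,q)$, numbered $1,2,3$. Then $u_3=\rho u_1u_2$, where $\rho=p/a$ has weight zero, and the weights $\theta_1,\theta_2,\theta_1+\theta_2$ of the $u_i$ are non-zero. The subset $\{1\}$ is isolated unless $\theta_1=\theta_2$ or $\theta_1=-2\theta_2$, and $c_{\{2,3\}}-c_{\{1\}}$ has residue $2\theta_1$. The same holds with $1$ and $2$ exchanged. The equalities $\theta_1=-2\theta_2$ and $\theta_2=-2\theta_1$ cannot both hold, so (\ref{two isolated}) applies if $\theta_1\neq\theta_2$.

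If $\theta_1=\theta_2$, then $\emptyset$ and $\{1,2,3\}$ are isolated, and the component of weight $2\theta_1$ is
\[
u_1u_2\bigl((1+\rho)\omega_3+\rho c_\emptyset-c_{\{1,2,3\}}\bigr).
\]
Therefore $\nu\leq v(1+\rho)+3\eps\leq\eta+3\eps$.

\smallskip
{\it Four moving edges.} Here $\sum_es_e\omega_e=0$. Writing $\sigma_I=\sum_{e\in I}s_e\omega_e$, we have $c_I=\kappa+\sigma_I$ and $c_{I^c}=\kappa-\sigma_I$.

We start by finding an isolated subset. Identify formal monomials of degree zero in $a,b,p,q$ with the lattice $A=\{n\in\bZ^4\mid\sum n_i=0\}$, of covolume $2$. The coordinates of $u_I/u_J$ lie in $[-2,2]$, so this vector either has squared length at most $10$ or is twice such a vector. Choose a maximal linearly independent family of vectors of weight zero and squared length at most $10$, and let $A_0$ be the saturation of its span in $A$. By Hadamard's inequality, the span has index at most $\max(10,10^{3/2}/2)<\ell$ in $A_0$. Hence all of $A_0$ has weight zero.

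Choose a homomorphism $\varphi:\bZ^4\to\bR$ whose kernel on $A$ is $A_0$. It is non-zero on elements of $A$ of non-zero weight, and $\varphi(u_I)=\varphi(u_J)$ whenever $u_I,u_J$ have the same weight. The subset $I_0=\{e\mid\varphi(u_e)>0\}$ is the unique maximizer of $\varphi(u_I)$, so it is isolated.

Suppose that $a,b,p,q$ have four distinct weights. The two pairs of opposite edges give the same monomial $ab/pq$. Thus $m\leq15$, and $I_0$ is not such a pair. If $I_0$ is non-empty and proper, then $\sigma_{I_0}$ is a difference of two of $w_a,w_b,w_p,w_q$. It is a unit, and (\ref{two isolated}) applies to $I_0$ and $I_0^c$. Otherwise we may change the sign of $\varphi$ to make all $\varphi(u_e)$ positive. Since $\varphi(a)\neq\varphi(b)$ and $\varphi(p)\neq\varphi(q)$, a unique edge $e$ minimizes $\varphi(u_e)$, and (\ref{two isolated}) applies to $\emptyset$ and $\{e\}$. In both cases $\nu\leq3\eps$, and (\ref{basic estimate}) gives
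\begin{equation}\label{worst case}
v(h)\leq14\eta+7\eps<15\eta .
\end{equation}

Finally, suppose that two of the points have the same weight; by symmetry, these are $p$ and $q$. Let $\theta,\theta'$ be the weights of $a/p,b/p$. Every $u_I$ has weight $i\theta+j\theta'$ with $0\leq i,j\leq2$, so $m\leq9$. Since $c_{I_0}+c_{I_0^c}=2\kappa$, we have $v(\kappa)\geq\nu-4\eps$. Hence
\[
P_0=P-\kappa\prod_e(u_e-1)=\sum_I(-1)^{|I|}\sigma_Iu_I
\]
satisfies $\nu(P_0)\geq\nu-8\eps$. If $\theta\neq\theta'$, the component of $P_0$ of weight $\theta+\theta'$ is
\[
(w_a-w_b)\frac{ab}{p^2}\Bigl(1-\frac pq\Bigr)\Bigl(1+\frac pq\Bigr).
\]
If $\theta=\theta'$, put $\omega=w_a+w_b-w_p-w_q$, which is a unit. The components of $P_0$ of weights $\theta$ and $3\theta$ are $P_1=-\sum_es_e\omega_eu_e$ and $P_3=\frac{ab}{pq}\sum_es_e(\omega-\omega_e)u_e$, so
\[
\frac{pq}{ab}P_3-P_1=\omega\,\frac ap\Bigl(1-\frac ba\Bigr)\Bigl(1-\frac pq\Bigr).
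\]
In either case (H2) yields $\nu(P_0)\leq2\eta+3\eps$. By (\ref{basic estimate}), $v(h)\leq10\eta+15\eps<15\eta$.
\end{proof}

\section{Differentials along a chain}

Let $K$ be a finite extension of $\bQ_\ell$. To a chain we attach the fields and numbers
\[
F_1=K(\mu_\ell),\qquad F_{j+1}=F_j(X_j^{1/\ell})=F_j(R_{j+1}^\times),
\]
\[
\delta_j=\max_{x\in X_j}\delta(x),\qquad t_j=d(F_j)-\delta_j .
\]
Note that $X_j\subset F_j$, and that $\delta_j$ is independent of $K$. By (\ref{power criterion}), the inequality $t_j<1$ guarantees that some element of $X_j$ is not an $\ell$-th power in $F_j$. We will establish it by induction, beginning with a direct computation.

\begin{lm}\label{first level}
Every $\lambda\in\Lambda_1$ has $\delta(\lambda)\geq1-2\eta$. If $K/\bQ_\ell$ is unramified and $\lambda\in\Lambda_1$ is an $\ell$-th power in $K_\infty$, then $\lambda\in W$.
\end{lm}

\begin{proof}
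Let $K$ be unramified and $F=K(\mu_\ell)$, so that $d(F)=1$. Take $\pi=\zeta-1$ as the uniformizer, with $\zeta$ a generator of $\mu_\ell$. Then $\partial_F\zeta=\pi/\zeta$, and for $k$ prime to $\ell$ the binomial expansion gives
\[
\partial_F(\zeta^k-1)\equiv1+\frac{k-1}2\,\partial_F\zeta+\frac{k^2-1}{12}\,\pi^2\pmod{\pi^3}.
\]
The number $\lambda$ is a cross-ratio of points of $\{0,\infty\}\cup\mu_\ell$. With edges as in the previous section, $\lambda=\pm\zeta^i\prod_e(\zeta^{k_e}-1)^{s_e}$, where $u_e=\zeta^{k_e}$. If one of $\sum s_e$ and $\sum s_ek_e^2$ is non-zero modulo $\ell$, then $v(\partial_F(\zeta^r\lambda))\leq2\eta$ for all $r$. Thus $\delta(\lambda)\geq1-2\eta$, and $\lambda$ is not an $\ell$-th power in $K_\infty$ by (\ref{cyclotomic kummer}).

This applies when there is one edge. It also applies when there are four, because $\sum s_ek_e^2\equiv-2(i_1-i_2)(i_3-i_4)$ for $\lambda=[\zeta^{i_1},\zeta^{i_2};\zeta^{i_3},\zeta^{i_4}]$. With two edges it applies unless $k_e\equiv-k_{e'}$. In that case, and when there are no edges, $\lambda=\pm\zeta^r$ with $\ell\nmid r$, so $\lambda\in W$ and $\delta(\lambda)=1-\eta$.
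\end{proof}

The next lemma identifies $f_Q$ with the leading part of the differential of a cross-ratio.

\begin{lm}\label{one step}
Consider a chain of length $j+1\geq2$, and put $F=F_j$, $F'=F_{j+1}$, $R=R_{j+1}$. Assume that $t_j<1$, that $\delta_j\geq16\eta$, and that $v(\lambda+1)\leq\ell\eta$ for all $\lambda\in\Lambda_j$. Then there are elements $w_z\in\cO_F$ and $\beta\in F'$ with the following properties.
\begin{enumerate}[(i)]
\item Conditions {\rm(H1)} and {\rm(H2)} hold, and $R^\times$ contains two points of different weights.
\item $v(\beta)=d(F')-\delta_j-1\leq\eta$.
\item $v(\partial_{F'}[a,b;p,q]-\beta f_Q)\geq v(\beta)+15\eta$ for every quadruple $Q=(a,b,p,q)$ in $R$.
\item For every $\zeta\in W\cap F'$ there is $\kappa\in F$ with $v(\partial_{F'}\zeta-\beta\kappa)\geq v(\beta)+15\eta$.
\end{enumerate}
\end{lm}

\begin{proof}
Fix representatives $\partial_Fx$ for $x\in X_j$, with $\partial_F1=0$. Let $\alpha$ be one of least valuation, so that $v(\alpha)=t_j$. Put
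\[
w_z=\partial_F(z^\ell)/\alpha,\qquad\beta=\alpha\,\partial_{F'}\pi_F/\ell .
\]
If $\prod z^{n_z}\in F$, then $\alpha\sum n_zw_z\equiv0$ modulo $\ell$, which implies (H1) because $t_j<1$. Every element of $X_j$ has a root in $R^\times$, so both $0$ and $1$ occur among the $w_z$. If $v(z/z'+1)>\eta$, then $\lambda=(z/z')^\ell$ lies in $\Lambda_j$ and has $v(\lambda+1)>\ell\eta$, contrary to our assumption. The rest of (H2) is Lemma \ref{distances}. This proves (i), and (ii) follows from Lemmas \ref{chain rule} and \ref{different bound}.

We have $\ell\,\partial_{F'}z\equiv\ell\beta w_z$ modulo elements of valuation at least $d(F')$. Therefore
\begin{equation}\label{root differential}
v(\partial_{F'}z-\beta w_z)\geq d(F')-1=v(\beta)+\delta_j\geq v(\beta)+16\eta .
\end{equation}
Since $F'/F$ has exponent dividing $\ell$, every $\zeta\in W\cap F'$ has $\zeta^\ell\in F$. The same computation then proves (iv), with $\kappa=\partial_F(\zeta^\ell)/\alpha$.

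Let $x\neq y$ be points of $R^\times$, ordered so that $u=x/y$ is integral. We have $x-y=y(u-1)$, $(u-1)\dlog(u-1)=u\dlog u$ and $v(u-1)\leq\eta$. So (\ref{root differential}) implies
\[
v\Bigl(\partial_{F'}(x-y)-\beta\,\frac{xw_x-yw_y}{x-y}\Bigr)\geq v(\beta)+15\eta .
\]
Adding these estimates over the factors of the cross-ratio, and using (\ref{root differential}) for the factors involving the point $0$, we get (iii).
\end{proof}

\begin{pr}\label{growth}
There is an integer $N\geq1$, depending only on $K$, such that the assumptions of Lemma \ref{one step} hold for every chain and every $j\geq N$. If $K/\bQ_\ell$ is unramified, one can take $N=1$.
\end{pr}

\begin{proof}
We claim that in every chain
\begin{equation}\label{delta growth}
\delta_{j+1}\geq\delta_j+1-15\eta\qquad(j\geq1).
\end{equation}
By Lemma \ref{different bound}, this inequality for a given $j$ implies, for any $K$, that
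\begin{equation}\label{t recursion}
t_{j+1}\leq\max(0,t_j-1)+16\eta .
\end{equation}
Moreover, $\delta_1\geq1-2\eta\geq16\eta$ and $t_1=d(K)-\delta_1$. In particular, $t_1\leq2\eta$ for unramified $K$.

Fix $j$ and assume (\ref{delta growth}) for all smaller indices and all chains. Take $K=\bQ_\ell$. Then $\delta_i\geq16\eta$ and $t_i\leq16\eta<1$ for all $i\leq j$, in every chain. By Lemma \ref{chains} and (\ref{power criterion}), no $\lambda\in\Lambda_j$ is an $\ell$-th power in $\bQ_\ell(\lambda)$. Neither is $-\lambda$, so $v(\lambda+1)\leq\ell\eta$. Thus Lemma \ref{one step} applies.

Let $p,q\in R_{j+1}$ be the points sent to $0,\infty$. Any two points of $R_{j+1}$ belong to a quadruple $Q=(a,b,p,q)$, so we can choose $Q$ to be mixed. Proposition \ref{cancellation} and Lemma \ref{one step} (iii) give $v(\partial_{F'}[a,b;p,q])<v(\beta)+15\eta$. Since $[a,b;p,q]$ is a ratio of elements of $X_{j+1}$,
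\[
\delta_{j+1}\geq\delta([a,b;p,q])>d(F')-v(\beta)-15\eta=\delta_j+1-15\eta .
\]
This proves the claim, and with it the two assumptions of Lemma \ref{one step} that do not involve $K$.

For arbitrary $K$, (\ref{t recursion}) gives $t_{j+1}\leq\max(16\eta,t_j-\frac19)$. Hence $t_j\leq16\eta$ once $j\geq9d(K)+1$, and for all $j$ if $K$ is unramified.
\end{proof}

\section{Cross-ratios that become $\ell$-th powers}

We keep $K$ and $N$ as in Proposition \ref{growth}. Call a chain of length $n$ {\it degenerate} if every element of $X_n$ is an $\ell$-th power in $(F_n)_\infty$, and {\it cyclotomic} if $X_n\subset W$. Degenerate chains will turn out to end in steps of two special types. The step from $X_j$ to $X_{j+1}$ has
\begin{itemize}
\item {\it type A} if $X_{j+1}$ is equal to $R_{j+1}^\times$, up to scaling and inversion;
\item {\it type B} if $R_{j+1}^\times=\{y,y',y''\}$, where $u=y'/y\notin F_j$ and $\xi=y'y''/y^2\in F_j$ satisfies $v(\xi-1)>4\eta$, and if, up to scaling and inversion, $X_{j+1}$ is a subset of
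\[
\{-u\Theta,\ 1,\ u^2/\xi\},\qquad\Theta=\frac{u-1}{u-\xi},
\]
containing $-u\Theta$.
\end{itemize}
The three displayed numbers are the values of $(z-y')/(z-y'')$ at $z=y,\infty,0$.

\begin{lm}\label{descent}
Consider a degenerate chain of length $j+1$, with $j\geq N$. Its last step has type A or B, and its truncation to length $j$ is degenerate. If the truncation is cyclotomic, then so is the chain.
\end{lm}

\begin{proof}
Use the notation of Lemma \ref{one step}, and let $p,q\in R$ be the points sent to $0,\infty$. By (\ref{cyclotomic kummer}), the cross-ratio of any quadruple $Q=(a,b,p,q)$ lies in $\zeta F'^{\times\ell}$ for some $\zeta\in W\cap F'$. Its image under $\partial_{F'}$ is thus congruent to $\partial_{F'}\zeta$ modulo $\ell$. Lemma \ref{one step} gives $\kappa\in F$ with
\[
v(f_Q-\kappa)\geq\min(1-\eta,15\eta)=15\eta .
\]
By Proposition \ref{cancellation}, every mixed quadruple $(a,b,p,q)$ is exceptional. We now determine $R$.

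If $\{p,q\}=\{0,\infty\}$, the step has type A. Suppose next that exactly one of the two points, say $p$, lies in $R^\times$. Choose $a\in R^\times$ of weight different from that of $p$. For every remaining point $b$, the quadruple $(a,b,p,q)$ is mixed and hence falls under (B). So $b\in R^\times$ and $v(ab/p^2-1)>4\eta$. By (H2) there is only one such $b$, and the step has type B with $y=p$.

Finally, suppose that $p,q\in R^\times$. Then $|R^\times|\leq3$, since otherwise there would be a mixed quadruple $(a,b,p,q)$ inside $R^\times$. If $|R^\times|=2$, then $R=\{p,q,0,\infty\}$ and the step has type A. If $R^\times=\{a,p,q\}$, complete it to a quadruple by a point of $R\cap\{0,\infty\}$. This quadruple falls under (B), and the step has type B with $y=a$.

For a step of type A, each $x\in X_j$ is the $\ell$-th power of a ratio of elements of $X_{j+1}$, because $1\in X_j$. So $x$ has an $\ell^2$-th root in $F'_\infty$. The abelian extension $F'_\infty/F_\infty$ has exponent dividing $\ell$, which forces $x\in F_\infty^{\times\ell}$.

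For a step of type B, $F'=F(u)$ has degree $\ell$ over $F$. Put $x=u^\ell\in\Lambda$. Then
\[
N_{F'/F}(\Theta)^{-1}=1+\frac{1-\xi^\ell}{x-1},\qquad v\Bigl(\frac{1-\xi^\ell}{x-1}\Bigr)>1+4\eta-(2\eta+\eps)>\ell\eta
\]
by Lemma \ref{distances}, so the norm of $\Theta$ is an $\ell$-th power in $F$. At least one of $-u\Theta$ and $-\xi u^{-1}\Theta$ is a ratio of elements of $X_{j+1}$, and thus lies in $(W\cap F')F'^{\times\ell}$. Taking its norm shows that $x\in(W\cap F)F^{\times\ell}$. Every element of $X_j$ is a product of powers of $x$ and $\xi^\ell$, so the truncation is degenerate in this case as well.

If $X_j\subset W$, then $R^\times\subset W$. For type B this forces $\xi=1$ and $\Theta=1$. For both types it follows that $X_{j+1}\subset W$.
\end{proof}

This lemma suffices when $N=1$. Over a ramified field we also have to exclude long degenerate chains that are not cyclotomic. Call a step of type B {\it inexact} if $\xi\neq1$.

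\begin{lm}\label{inexact}
Suppose that all sufficiently late steps of an infinite chain have type A or B. Then only finitely many steps are inexact.
\end{lm}

\begin{proof}
Put $T_j=\{x'x''/x^2\mid x,x',x''\in X_j\}$, allowing repetitions among $x,x',x''$, and let
\[
A_j=\sup\{v(\zeta r-1)\mid r\in T_j,\ \zeta\in W,\ \zeta r\neq1\}.
\]
This number is at least $\eta$, and is unchanged if $X_j$ is scaled or inverted. It is finite, because for a given $r$ at most one $\zeta$ has $v(\zeta r-1)>\eta$. An inexact step starting at $X_j$ requires $A_j\geq v(\xi^\ell-1)=1+v(\xi-1)>1$. It is therefore enough to show that every step of type A or B satisfies
\begin{equation}\label{precision drops}
A_{j+1}\leq\max(\eta,A_j-1+2\eta).
\end{equation}

Let $r\in T_{j+1}$ and $\zeta\in W$ satisfy $\eta<v(\zeta r-1)<\infty$. If $\pm r^{\pm\ell}\in T_j$ for some choice of signs, then raising $\zeta r$ to the power $\ell$ gives $v(\zeta r-1)\leq A_j-1$. This applies to every $r$ unless the step is inexact. For an inexact step it applies to those $r$ in which $\Theta$ does not occur.

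In the remaining case $r=\pm u^i\xi^{i'}\Theta^k$ with $1\leq|k|\leq2$. Choose $\sigma\in\Gal(\obQ_\ell/F_j)$ with $\sigma(u)=\zeta_0u$ and $\zeta_0\neq1$, and put $g=\sigma(\Theta)/\Theta$. Then
\[
g-1=\frac{u(1-\zeta_0)(\xi-1)}{(u-1)(\zeta_0u-\xi)} .
\]
By Lemma \ref{distances}, $v(\zeta_0u-\xi)=v(\zeta_0u-1)$, and the valuation of $u/((u-1)(\zeta_0u-1))$ lies in $[-2\eta,\eps]$. Hence $\eta<v(g-1)\leq v(\xi-1)+2\eta$. We have $\sigma(\zeta r)/(\zeta r)=\zeta'g^k$ for some $\zeta'\in W$, so
\[
v(\zeta r-1)\leq v(\zeta'g^k-1)\leq v(g-1)\leq A_j-1+2\eta .
\]
This proves (\ref{precision drops}).
\end{proof}

\begin{pr}\label{kummer main}
For a finite extension $K$ of $\bQ_\ell$, the set of $\lambda\in\Lambda\setminus W$ that are $\ell$-th powers in $K(\lambda)_\infty$ is finite. It is empty if $K/\bQ_\ell$ is unramified.
\end{pr}

\begin{proof}
By Lemma \ref{chains}, each such $\lambda$ gives a degenerate chain, ending in $\{1,\lambda\}$, that is not cyclotomic. If $K$ is unramified, degenerate chains of length $1$ are cyclotomic by Lemma \ref{first level}. Since $N=1$, Lemma \ref{descent} then shows that all degenerate chains are cyclotomic.

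For general $K$, suppose that the set is infinite. There are then degenerate non-cyclotomic chains of arbitrarily large length. By Lemma \ref{descent}, their truncations of length at least $N$ have the same two properties. There are finitely many chains of each length, so K\"onig's lemma gives an infinite chain all of whose truncations of length at least $N$ are degenerate and not cyclotomic. In particular, the field $L=(F_j)_\infty$ is independent of $j\geq N$.

By Lemmas \ref{descent} and \ref{inexact}, from some index $J\geq N$ on, every step has type A, or has type B with $\xi=\Theta=1$. For such a step, each element of $X_j$ is an $\ell$-th power in the group generated by $W$ and $X_{j+1}$. Hence every $x\in X_J$ has $\ell^n$-th roots in $L$ for all $n$.

The Kummer class of $x$ in $H^1(F_J,\bZ_\ell(1))$ therefore lies in the finite group $H^1(\Gal(L/F_J),\bZ_\ell(1))$. So a power of $x$ belongs to $\bigcap_nF_J^{\times\ell^n}$, which is also finite, and $x$ is a root of unity. As $x\in E$, it lies in $W$. This means that the truncation of length $J$ is cyclotomic, a contradiction.
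\end{proof}

\section{Proof of Theorems \ref{main theorem} and \ref{tower theorem}}

It remains to carry out the computation of Example \ref{norm example}. Let $M\subset\obQ$ be a field containing $\mu_{\ell^\infty}$. The normalized norm
\[
\tau:\obQ^\times\to M^\times\otimes\bQ,\qquad\tau(x)=N_{M'/M}(x)\otimes\frac1{[M':M]},
\]
is a homomorphism, independent of the finite extension $M'/M$ containing $x$. We write its target additively. Let $B$ be the set of $\lambda\in\Lambda\setminus W$ that are $\ell$-th powers in $M(\lambda)$.

\begin{lm}\label{norms}
The group $\tau(E)$ is contained in the $\bZ[1/\ell]$-module $V$ generated by $\tau(C)$ and the elements $\tau(1-u)$ with $u^\ell\in B$.
\end{lm}

\begin{proof}
We prove that $\tau(\Lambda_n)\subset V$ by induction, the case $n=0$ being empty. An element of $\Lambda_{n+1}$ is, up to sign, a product of numbers $u^{\pm1}$ and $(1-u)^{\pm1}$, where $u\in\Lambda$ and $\lambda=u^\ell$ lies in $\Lambda_n\cup\{1\}$. We have $\tau(u)=\tau(\lambda)/\ell\in V$, so it remains to treat $1-u$.

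If $\lambda\in W$, then $u\in W$, and $u\neq\pm1$ because $1-u$ is an $\ell$-unit. Thus $1-u$ equals $1-\zeta$ or $(1-\zeta^2)/(1-\zeta)$ for some $1\neq\zeta\in\mu_{\ell^\infty}$, and belongs to $C$. If $\lambda\in B$, then $\tau(1-u)\in V$ by definition. In all other cases $T^\ell-\lambda$ is irreducible over $M(\lambda)$, and $\tau(1-u)=\tau(1-\lambda)/\ell$ lies in $V$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Take $M=\obQ\cap\bQ_\ell^{\ab}$. By the local Kronecker--Weber theorem, $\bQ_\ell^{\ab}$ is the union of the fields $K_\infty$ with $K/\bQ_\ell$ finite and unramified. So $B$ is empty by Proposition \ref{kummer main}. For $x\in E\cap M$ we have $\tau(x)=x\otimes1$. By Lemma \ref{norms}, some $x^{\ell^k}$ differs from an element of $C$ by a root of unity. This root of unity lies in $E$, hence in $W\subset C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class number formula}]
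Let $U_m$ be the group of $\ell$-units of $\bQ(\mu_{\ell^m})$, and let $x\in E\cap U_m$. By Theorem \ref{main theorem}, $x^{\ell^k}\in C_n$ for some $k$ and some $n\geq m$. The norm from $\bQ(\mu_{\ell^n})$ to $\bQ(\mu_{\ell^m})$ maps $C_n$ into $C_m$, so $x^{\ell^{k+n-m}}\in C_m$. Conversely, $E$ contains all $\ell$-power roots of elements of $C_m$. Therefore $(E\cap U_m)/C_m$ is the Sylow $\ell$-subgroup of $U_m/C_m$, a group of order $h_m^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower theorem}]
Take $M=K(\mu_{\ell^\infty})$. Proposition \ref{kummer main}, applied to the completion of $K$ in $\obQ_\ell$, shows that $B$ is finite. By Lemma \ref{norms}, the space $((E\cap M)/C)\otimes\bQ$ embeds into $\bQ V/\bQ\tau(C)$, which is finite-dimensional.
\end{proof}

\section{Complements and questions}

\subsection{Nested radicals}
Proposition \ref{kummer main} also determines the degrees of the simplest higher circular units.

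\begin{cor}
Let $x_0\in\Lambda\setminus W$, for example $x_0=1-\zeta$ with $1\neq\zeta\in\mu_\ell$. Put $x_{n+1}=1-x_n^{1/\ell}$, with any choice of roots. Then $x_n$ has degree $\ell^n$ over $\bQ_\ell^{\ab}(x_0)$.
\end{cor}

\begin{proof}
All $x_n$ lie in $\Lambda$, and $x_n=(1-x_{n+1})^\ell$. If $x_n\notin W$, then $x_{n+1}$ has degree $\ell$ over $\bQ_\ell^{\ab}(x_n)$ by Proposition \ref{kummer main}. In particular $x_{n+1}\notin W$, and the claim follows by induction.
\end{proof}

\subsection{Small primes}\label{small primes}
The bound $\ell\geq19$ comes mainly from (\ref{worst case}), combined with the loss of $2\eta$ in Lemma \ref{first level} and of $\eta$ in Lemma \ref{one step}. Some restriction is needed in Proposition \ref{kummer main}, since its last assertion fails for $\ell=2$ by Example \ref{accident example}. On the other hand, for any odd $\ell$ the conclusion of Corollary \ref{class number formula} is automatic when $h_m^+$ is a power of $\ell$, because $E$ then contains all of $U_m$. No such argument is available for Theorem \ref{tower theorem}.

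\begin{question}
Does Theorem \ref{tower theorem} hold for $\ell\leq17$, and in particular for $\ell=2$?
\end{question}

\subsection{Covers of higher genus}
Elementary sets are sets of cusps on covers of genus zero of $\bP^1\setminus\{0,1,\infty\}$ whose monodromy group is an $\ell$-group. One can enlarge $E$ by allowing such covers of any genus. Let $E'$ be generated by the numbers $g(a)/g(b)$, where $g$ is an invertible function on a connected cover of this kind, and $a,b$ are cusps at which $g$ has neither a zero nor a pole. The proof of Lemma \ref{norms} uses that an invertible function on a curve of genus zero is a product of linear factors, and it does not apply to $E'$.

\begin{question}
Is $E'\cap\bQ(\mu_{\ell^\infty})$ equal to $E\cap\bQ(\mu_{\ell^\infty})$?
\end{question}

\begin{thebibliography}{BLR98}

\bibitem[AI88]{anderson-ihara}
G. Anderson and Y. Ihara, \emph{Pro-$l$ branched coverings of $\mathbf P^1$ and higher circular $l$-units}, Ann. of Math. (2) \textbf{128} (1988), 271--293.

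\bibitem[BLR98]{bilu-lev-ruzsa}
Y. Bilu, V. Lev and I. Ruzsa, \emph{Rectification principles in additive number theory}, Discrete Comput. Geom. \textbf{19} (1998), 343--353.

\bibitem[Bro12]{brown}
F. Brown, \emph{Mixed Tate motives over $\bZ$}, Ann. of Math. (2) \textbf{175} (2012), 949--976.

\bibitem[Coh00]{cohen}
H. Cohen, \emph{Advanced topics in computational number theory}, Graduate Texts in Mathematics 193, Springer, 2000.

\bibitem[Fon82]{fontaine}
J.-M. Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. \textbf{65} (1982), 379--409.

\bibitem[Iha91]{ihara}
Y. Ihara, \emph{Braids, Galois groups, and some arithmetic functions}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990), Math. Soc. Japan, 1991, 99--120.

\bibitem[Ish23]{ishii}
S. Ishii, \emph{On the kernels of the pro-$p$ outer Galois representations associated to once-punctured CM elliptic curves}, arXiv:2312.04196.

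\bibitem[Kat89]{kato}
K. Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. \textbf{83} (1989), 101--131.

\bibitem[RT18]{rasmussen-tamagawa}
C. Rasmussen and A. Tamagawa, \emph{Cyclic covers and Ihara's question}, arXiv:1803.08524.

\bibitem[Ser79]{serre}
J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem[Sha02]{sharifi}
R. Sharifi, \emph{Relationships between conjectures on the structure of pro-$p$ Galois groups unramified outside $p$}, Proc. Sympos. Pure Math. \textbf{70} (2002), 275--284.

\bibitem[Was97]{washington}
L. Washington, \emph{Introduction to cyclotomic fields}, second edition, Graduate Texts in Mathematics 83, Springer, 1997.

\end{thebibliography}

\end{document}
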